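\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.3cm]{geometry}
\allowdisplaybreaks
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}{Remark}[section]
\renewcommand{\div}{\operatorname{div}}
\newcommand{\esssup}{\operatorname*{ess\,sup}}
\newcommand{\T}{\mathbb T^3}
\newcommand{\bS}{\mathbb S}
\newcommand{\bA}{\mathbb A}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}
\newcommand{\cR}{\mathcal R}
\newcommand{\cT}{\mathcal T}
\newcommand{\na}{\nabla}
\newcommand{\ls}{\lesssim}
\newcommand{\ti}{\theta_\infty}
\newcommand{\vt}{\vartheta}

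\title{Eventual Regularity and Large-Time Behavior of Weak Solutions to the Three-Dimensional Full Compressible Navier--Stokes Equations with Large Initial Data}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the full compressible Navier--Stokes system on the three-dimensional torus. The gas is ideal and polytropic, with the cold-pressure and radiation corrections used in the weak-solution theory of Feireisl and Novotn\'y; the monatomic exponent $5/3$ is included. The transport coefficients depend on the temperature only. We prove that every weak solution, with arbitrarily large data and possibly with vacuum, becomes regular after a finite time. From that time on, the density is bounded, the temperature is bounded above and away from zero, and the velocity and temperature are H\"older continuous and satisfy Hoff's estimates. They converge exponentially to equilibrium in Sobolev norms. The waiting time is controlled by the mass, energy and entropy of the data. No upper bound for the density is assumed at any time.
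\end{abstract}

\section{Introduction and main results}

The density $\rho$, velocity $u$ and absolute temperature $\theta$ of a viscous, heat-conducting gas on $\T=\mathbb R^3/\mathbb Z^3$ obey
\begin{equation}\label{ns}
\begin{cases}
\rho_t+\div(\rho u)=0,\\
(\rho u)_t+\div(\rho u\otimes u)+\na p=\div\bS,\\
(\rho s)_t+\div(\rho su)-\div\dfrac{\kappa\na\theta}{\theta}
=\dfrac1\theta\Big(\bS:\na u+\dfrac{\kappa|\na\theta|^2}{\theta}\Big),
\end{cases}
\end{equation}
where
\[
\bS=\bS(\theta,\na u)=\mu(\theta)\big(\na u+\na u^T-\tfrac23\div u\,\mathbb I\big)+\zeta(\theta)\div u\,\mathbb I .
\]
The pressure, internal energy and entropy are
\begin{equation}\label{eos}
\begin{gathered}
p=\rho\theta+P(\rho)+\frac a3\theta^4,\qquad
\rho e=c_v\rho\theta+\frac{P(\rho)}{\gamma-1}+a\theta^4,\\
\rho s=c_v\rho\log\theta-\rho\log\rho+\frac{4a}3\theta^3,\qquad P(\rho)=a_0\rho^\gamma,\quad\gamma\ge\frac53 .
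\end{gathered}
\end{equation}
Here $c_v,a,a_0$ are arbitrary positive constants. We assume that $\mu,\zeta,\kappa\in C^\infty([0,\infty))$, that $\mu$ and $\zeta$ are globally Lipschitz, and that
\begin{equation}\label{coef}
\mu(\theta)\ge c(1+\theta),\qquad \zeta(\theta)\ge0,\qquad
c(1+\theta^\alpha)\le\kappa(\theta)\le C(1+\theta^\alpha)
\end{equation}
for some $\alpha\ge3$ and $c,C>0$.

Near equilibrium, global solutions of the heat-conducting system were obtained by Matsumura and Nishida \cite{MN}, by Hoff \cite{H97} for discontinuous data, and by Huang and Li \cite{HL18} in the presence of vacuum. In these works the density is bounded initially. For large data, Lions \cite{L} and Feireisl, Novotn\'y and Petzeltov\'a \cite{FNP} constructed weak solutions of the barotropic system. Feireisl \cite{F} and Feireisl and Novotn\'y \cite{FN} did so for the full system. These solutions coincide with a classical solution as long as one exists \cite{FN12}, and they converge to equilibrium in norms controlled by the energy \cite{FP}. In the barotropic case the rate is exponential \cite{PS}. Finer information has usually required an upper bound for the density, see \cite{D,WZ}. Such a bound can fail in finite time: Merle, Rapha\"el, Rodnianski and Szeftel \cite{MRRS} found smooth barotropic flows that implode.

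For large data, density bounds are known in two dimensions when the bulk viscosity grows with the density. Vaigant and Kazhikhov \cite{VK} treated the law $\rho^\beta$ with $\beta>3$. The range was extended to $\beta>4/3$ in \cite{HL16}, to $\beta>1$ in \cite{FJLL}, and to $\beta=1$ in \cite{LLY,FHL}. Lei and Song \cite{LS} recently carried this theory over to the heat-conducting ideal gas. For nearly linear bulk viscosity they obtained global strong solutions, time-uniform bounds for the density and temperature, and exponential decay on the torus.

This paper asks what remains of these conclusions in three dimensions, when the viscosities do not depend on the density. We show that the uniform bounds and the exponential decay hold for every weak solution after a finite time. This is the counterpart of Leray's theorem \cite{Le} that weak solutions of the incompressible equations are eventually smooth. To our knowledge, no such result was available for the heat-conducting system.

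\begin{definition}\label{def}
A triple $(\rho,u,\theta)$ with $\rho\ge0$, $\rho\not\equiv0$ and $\theta>0$ a.e.\ is a \emph{weak solution} on $\T\times(0,\infty)$ if the following hold.

(i) $\rho^\gamma,\rho|u|^2,\theta^4\in L^\infty(0,\infty;L^1)$, and $u,\log\theta,\theta^{\alpha/2}\in L^2(0,T;H^1)$ for every $T$.

(ii) The first two equations of \eqref{ns} hold in distributions, and
$b(\rho)_t+\div(b(\rho)u)+(\rho b'(\rho)-b(\rho))\div u=0$
for every $b\in C^1([0,\infty))$ that is constant near infinity.

(iii) The third equation of \eqref{ns} holds in distributions with ``$\ge$'' in place of ``$=$''.

(iv) There are constants $E_0,S_0$ such that $\int(\frac12\rho|u|^2+\rho e)\,dx=E_0$ and $\int\rho s\,dx\ge S_0$ for a.e.\ $t$.
\end{definition}

Integrals without a domain are over $\T$. We write $\bar f=\int f\,dx$, $\|f\|_q=\|f\|_{L^q(\T)}$ and $\dot f=D_tf=f_t+u\cdot\na f$. Mass and momentum are conserved. The equilibrium $(\bar\rho,u_\infty,\ti)$ is determined by
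\[
\bar\rho\,u_\infty=\int\rho u\,dx,\qquad \bar\rho\,e(\bar\rho,\ti)=E_0-\tfrac12\bar\rho|u_\infty|^2 ,
\]
where $\ti>0$ by Jensen's inequality. Our main result is the following.

\begin{theorem}\label{th1}
Assume \eqref{eos} and \eqref{coef}, and let $(\rho,u,\theta)$ be any weak solution. There are constants $T_*$ and $C$, depending only on the constitutive laws and on $\bar\rho,\ti,S_0$, such that
\begin{equation}\label{bounds}
0\le\rho\le C,\qquad \tfrac12\ti\le\theta\le2\ti\qquad\text{a.e.\ in }\T\times(T_*,\infty),
\end{equation}
and, for a.e.\ $t>T_*$,
\begin{equation}\label{hoff}
\|u-u_\infty\|_{W^{1,6}}+\|\theta\|_{H^2}+\|\sqrt\rho\,\dot u\|_2+\|\dot\theta\|_2
+\int_t^{t+1}\big(\|\dot u\|_{H^1}^2+\|\dot\theta\|_{H^1}^2\big)dt'\le C .
\end{equation}
For $t>T_*$ the functions $u$ and $\theta$ are H\"older continuous in $(x,t)$, and
\begin{equation}\label{strong}
\begin{aligned}
\rho\dot u&=\div(\bS-p\,\mathbb I),\\
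(c_v\rho+4a\theta^3)\dot\theta&=\div(\kappa\na\theta)+\bS:\na u-\theta\,\partial_\theta p\,\div u
\end{aligned}
\end{equation}
hold almost everywhere. Moreover, for $1\le p_0<\infty$ and $1\le q<6$ there are $C',c'>0$ such that
\begin{equation}\label{decay}
\|\rho-\bar\rho\|_{p_0}+\|u-u_\infty\|_{W^{1,q}}+\|\theta-\ti\|_{W^{1,q}}\le C'e^{-c't}\qquad\text{for a.e.\ }t>T_* .
\end{equation}
\end{theorem}

Theorem \ref{th1} rests on a regularity criterion that involves only the entropy deficit
\[
\cE_*(t)=\ti\int\big(\bar\rho\,s(\bar\rho,\ti)-\rho s(\rho,\theta)\big)\,dx\ge0 .
\]

\begin{theorem}\label{th2}
Assume \eqref{eos} and \eqref{coef}. For every $\tau>0$ there are $\varepsilon,C>0$, depending only on $\tau,\bar\rho,\ti$ and the constitutive laws, with the following property. If a weak solution satisfies $\cE_*(t)\le\varepsilon$ for a.e.\ $t>t_0$, then \eqref{bounds}--\eqref{strong} hold with $T_*=t_0+\tau$.
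\end{theorem}

\begin{remark}
For $\gamma=5/3$, $c_v=3/2$ and $\alpha=3$, our assumptions are a case of those of \cite[Theorem 3.1]{FN}, with the function $Z+a_0Z^{5/3}$ in the molecular pressure. That theorem provides weak solutions for large data with finite energy and entropy, allowing vacuum. It is stated in bounded domains, and its construction applies equally on the torus. Our proofs use only Definition \ref{def}.
\end{remark}

\begin{remark}
In Theorem \ref{th2} the density and temperature may be unbounded at time $t_0$. One cannot expect smoothness in place of \eqref{hoff}, because jumps of the density are transported by the flow \cite{H95,H97}. We do not exclude singularities before $T_*$. The proof uses $a,a_0>0$ and the linear growth of $\mu$ at high temperature, so it does not cover the uncorrected ideal gas with constant shear viscosity.
\end{remark}

Leray's argument starts a smooth solution at a time when $\|\na u\|_2$ is small, and then uses weak--strong uniqueness. Neither step is available here. There is no time at which the density is known to be smooth, or even bounded. Moreover, the scaling of the barotropic equations (see \cite{XZ}) multiplies $\|\na u\|_2^2$ by $\ell^{(\gamma-3)/(\gamma+1)}$ in three dimensions. Thus $H^1$ is supercritical when $\gamma<3$.

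We compare the weak solution instead with a sequence of regular flows. Each one solves a linear problem whose coefficients contain the \emph{actual} density, truncated where $P(\rho)$ exceeds a level $K$. No regularity of the density is then needed. The truncated pressure makes the comparison flow expand wherever the gas is very dense, and this damps the potential energy above the level at a rate of order $K$. After a time of order $1/K$, the dissipation lets us restart with a higher level and a smaller error. We keep the error below $K^{-4}$. The waiting times are summable, so the error vanishes in finite time.

The relative entropy computation follows Feireisl and Novotn\'y \cite{FN12}. The estimates for material derivatives and the effective viscous flux follow Hoff \cite{H95,H97}, and the density truncations are those of \cite{FNP}.

\section{Preliminaries}

By Galilean invariance we assume $u_\infty=0$. The notation $A\ls B$ means $A\le CB$. Constants depend only on $\bar\rho,\ti$ and the constitutive laws, and in Lemma \ref{lem:decay} also on $S_0$. Norms $L^p_tL^q$ are taken over the time interval under consideration. We put
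\[
\cT f=f_t+\div(fu).
\]
A time is called \emph{admissible} if it is a Lebesgue point, with values in $L^1$, of $\rho u$ and of all the terms in the energy and entropy densities. Almost every time is admissible, and the weak formulations can be integrated from such a time.

The following chain rule is a consequence of the commutator lemma of DiPerna and Lions \cite{DL}.

\begin{lemma}\label{lem:chain}
Let $u\in L^2_tH^1$. Suppose that $f\in L^\infty_tL^{15}$ is vector valued and that $D_tf:=\cT f-f\div u$ belongs to $L^2_tL^{3/2}$. If $Y\in C^1$ and $|Y'(f)|\ls1+|f|^2$, then $\cT Y(f)=Y'(f)D_tf+Y(f)\div u$.
\end{lemma}

We combine velocity and temperature into four-component vectors, and set
\begin{gather*}
U=(u,\theta-\ti),\qquad W=(w,\Theta-\ti),\qquad
m(r,\Theta)=\operatorname{diag}(r,r,r,c_vr+4a\Theta^3),\\
\bA(\vt)\na W=\big(\bS(\vt,\na w),\kappa(\vt)\na\Theta\big),\qquad \Sigma(r,\Theta)=\big(p(r,\Theta)\mathbb I,0\big),\\
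F(r,W)=\big(0,\ \bS(\Theta,\na w):\na w-\pi(r,\Theta)\div w\big),\qquad \pi(r,\Theta)=r\Theta+\tfrac{4a}3\Theta^4,\\
\cN(r,W)=\div\big(\bA(\Theta)\na W-\Sigma(r,\Theta)\big)+F(r,W).
\end{gather*}
Then \eqref{strong} reads $m(\rho,\theta)\dot U=\cN(\rho,U)$. The two blocks of a vector $g$ are written $g=(g_u,g_\theta)$.

\begin{lemma}\label{lem:ell}
Let $\|\vt-\ti\|_\infty$ be sufficiently small and let $\cA=\div(\bA(\vt)\na\,\cdot\,)$. Then $\int\bA\na W:\na W\gtrsim\|\na W\|_2^2$. For $4/3\le q\le15$, each block of $\cA$ is an isomorphism from $W^{1,q}$ to $W^{-1,q}$ on functions of mean zero.

If $\div\bS(\vt,\na w)-\na p=f$, then $G=(\frac43\mu+\zeta)(\vt)\div w-p$ satisfies
\begin{equation}\label{flux}
\|G\|_\infty\ls\|G\|_1+\|f\|_{24/7}+\|\na\vt\|_{12}\|\na w\|_{24/5}.
\end{equation}
\end{lemma}

\begin{proof}
For $\vt=\ti$ the first assertions are the Korn and Calder\'on--Zygmund inequalities. They persist under small perturbations of the coefficients. With $\mu=\mu(\vt)$, the divergence of the equation is
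\[
\Delta G=\div\big(f-2\partial_j\mu\,\na w^j+2\div w\,\na\mu\big).
\]
Since $W^{1,24/7}\subset L^\infty$, this gives \eqref{flux}.
\end{proof}

For $M\ge1$, the mollifier $J=e^{\Delta/M^2}$ satisfies
\begin{equation}\label{moll}
\begin{gathered}
\|Jf\|_{q}\ls M^{3/q_1-3/q}\|f\|_{q_1}\quad(q_1\le q),\qquad \|f-Jf\|_{H^{-1}}\ls M^{-1}\|f\|_2,\\
\|f-Jf\|_q\ls M^{1/2-3/q}\|\na f\|_2\quad(2\le q\le6).
\end{gathered}
\end{equation}
If $\omega\ge0$, $\int\omega\gtrsim1$ and $\|\omega\|_{3/2}\ls1$, then Poincar\'e's inequality gives
\begin{equation}\label{poin}
\|f\|_{H^1}^2\ls\|\na f\|_2^2+\int\omega|f|^2,\qquad
\|f\|_{H^1}^2\ls\|\na f\|_2^2+\int\omega|Jf|^2 .
\end{equation}

Next, let $\Theta$ range over a compact subset of $(0,\infty)$, and put
\[
\xi=\frac\theta\Theta,\qquad X=\xi^{\alpha/2}-1+\log\xi,\qquad
\Phi=c_v\rho\Theta(\xi-1-\log\xi)+a\Theta^4\big(\xi^4-\tfrac43\xi^3+\tfrac13\big).
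\]
Considering small, moderate and large $\xi$ separately, one finds
\begin{equation}\label{elem}
\begin{gathered}
|\xi-1|^2+|\xi^4-1-4(\xi-1)|\ls\Phi\ls(1+\rho)X^2+|X|^{8/3},\qquad \rho\theta\ls\rho+\Phi,\\
|\xi-1|+|\log\xi|\ls|X|,\qquad |\xi^3-1|\ls(1+\xi^{3/2})|X|,\\
|\xi-1-\log\xi|+|\xi^3-1-3(\xi-1)|+\kappa(\theta)^{-1}|\kappa(\theta)-\xi\kappa(\Theta)|^2\ls X^2,\\
|\na\xi|^2\ls|\na X|^2\asymp\kappa(\theta)|\na\log\xi|^2 .
\end{gathered}
\end{equation}

Finally, fix a smooth concave nondecreasing function $\chi$ with $\chi(z)=z$ for $z\le1$ and $\chi(z)=2$ for $z\ge3$. For $R\ge\max\{1,2\bar\rho\}$ define
\begin{gather*}
r=r_R(\rho)=R\chi(\rho/R),\qquad K=P(R),\qquad \cP_R=\int_{\{\rho>R\}}P(\rho),\\
H(\rho)=\rho\int_0^\rho\frac{P(z)-P(r_R(z))}{z^2}\,dz,\qquad
h(\rho)=\rho\int_0^\rho\frac{z-r_R(z)}{z^2}\,dz .
\end{gather*}
The functions $\rho-r$, $H$ and $h$ are nonnegative and vanish for $\rho\le R$. Also $R\ls K^{3/5}$, and $h\le\rho\log(\rho/R)$ for $\rho>R$. Hence
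\begin{equation}\label{trunc}
\begin{gathered}
\int(H+h)+\|\rho-r\|_q^q\ls\cP_R\quad(1\le q\le\tfrac53),\qquad
\|h\|_q\ls K^{3/5}(\cP_R/K)^{1/q}\quad(1\le q<\tfrac53),\\
\cP_{8R}\ls\int H,\qquad \cP_{8R}\ls\int\big(P(\rho)-P(r)\big).
\end{gathered}
\end{equation}

\section{Low-order estimates}

\subsection{Decay of the entropy deficit}

For a constant $\Theta>0$, let
\begin{equation}\label{ETh}
\cE_\Theta=\int\Big[\frac12\rho|u|^2+\Phi+\frac{P(\rho)-P(\bar\rho)-P'(\bar\rho)(\rho-\bar\rho)}{\gamma-1}
+\Theta\Big(\rho\log\frac\rho{\bar\rho}-\rho+\bar\rho\Big)\Big].
\end{equation}
Conservation of mass and energy gives $\cE_\Theta=E_0-\Theta\int\rho s-\bar\rho(e-\Theta s)(\bar\rho,\Theta)$. The function $\theta\mapsto(e-\Theta s)(\bar\rho,\theta)$ is smallest at $\theta=\Theta$. Therefore
\begin{equation}\label{Estar}
\cE_{\ti}=\cE_*,\qquad \cE_\Theta\ge(\Theta/\ti)\,\cE_* .
\end{equation}
The entropy inequality, \eqref{coef} and Korn's inequality give
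\begin{equation}\label{entropy}
\cE_*'+c\,\cD_*\le0,\qquad \cD_*=\|\na u\|_2^2+\int\kappa(\theta)|\na\log\theta|^2 .
\end{equation}

The next lemma adapts the usual Lyapunov argument (compare \cite{PS,LS}) to weak solutions of \eqref{ns}.

\begin{lemma}\label{lem:decay}
Every weak solution satisfies $\cE_*(t)\le Ce^{-ct}$ for a.e.\ $t>0$.
\end{lemma}

\begin{proof}
By (iv), $\cE_*\ls1$. Hence $\int\rho|\log\theta|\ls1$. Since $\int\rho u=0$, we also have $\|u\|_{H^1}\ls\|\na u\|_2$. Let $b=r_R(\rho)$ with $R=\max\{1,2\bar\rho\}$, and set
\[
\psi=\na\Delta^{-1}(b-\bar b),\qquad I=\int\rho u\cdot\psi,\qquad
B=\int\big(P(\rho)-P(\bar\rho)\big)(b-\bar\rho).
\]
The quantity $B$ is comparable to the sum of the last two integrals in \eqref{ETh}, and
\[
\|b-\bar b\|_2+\|\rho(b-\bar b)\|_{6/5}\ls B^{1/2}.
\]
In particular $|I|\ls\|\sqrt\rho\,u\|_2\|\psi\|_6\ls\cE_*$. We have $\|\na\psi\|_{15}\ls1$, and the renormalized equation gives $\|\psi_t\|_6\ls\|\na u\|_2$. Testing the momentum equation with $\psi$ therefore yields
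\[
I'\ge\int p\,(b-\bar b)-\int\bS:\na\psi-C\|\na u\|_2^2 .
\]
We claim that, for a.e.\ $t$,
\begin{equation}\label{claim}
I'\ge\tfrac12B-C\cD_*,\qquad \cE_*\ls B+\cD_* .
\end{equation}
If $\cD_*\ge1$, this follows from the energy bounds.

If $\cD_*\le1$, let $\Theta$ be a median of $\theta(\cdot,t)$. Poincar\'e's inequality gives $\|\log\xi\|_6\ls1$. Together with the bound for $\int\rho|\log\theta|$, this shows $|\log\Theta|\ls1$. Since $X$ has median zero, $\|X\|_6^2\ls\cD_*$. The second inequality in \eqref{claim} now follows from \eqref{elem} and \eqref{Estar}.

For the first, note that $\int\rho(b-\bar b)\ge0$, $\bar b\le\bar\rho$ and $\int P(\rho)\ge P(\bar\rho)$. Hence $\int p(\rho,\Theta)(b-\bar b)\ge B$. Moreover,
\[
\Big|\int\big(p(\rho,\theta)-p(\rho,\Theta)\big)(b-\bar b)\Big|\ls\cD_*^{1/2}B^{1/2},\qquad
\Big|\int\bS:\na\psi\Big|\ls\|\na u\|_2\big(B^{1/2}+\|X\|_6\big).
\]
This proves \eqref{claim}. For small $\delta>0$, we have $\cE_*-\delta I\asymp\cE_*$ and $(\cE_*-\delta I)'+c\,\cE_*\le0$. The lemma follows.
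\end{proof}

\subsection{Relative entropy with a truncated density}

Fix a level $R$. For $W=(w,\Theta-\ti)$ and a vector field $g$, put $y=u-w$ and
\begin{equation}\label{defs}
\begin{aligned}
\cE&=\int\Big(\frac12\rho|y|^2+\Phi+H(\rho)+\Theta h(\rho)\Big),\\
\cD&=\|y\|_{H^1}^2+\|X\|_{H^1}^2+K\int\big(P(\rho)-P(r)\big),\\
\cR&=\|\cN(r,W)-m(r,\Theta)g\|_{H^{-1}},\qquad E=\dot W-g .
\end{aligned}
\end{equation}
The material derivative is always taken along $u$. If $\|W\|_{W^{1,4}}$ is small, then \eqref{elem} gives
\begin{equation}\label{close}
\|U-W\|_{H^1}^2+\|\xi-1\|_{H^1}^2\ls\cD,\qquad
\|U-W\|_2^2\ls\cE+\|\rho-\bar\rho\|_{3/2}\,\cD .
\end{equation}

\begin{lemma}\label{lem:rel}
Let $\eta$ and $\esssup\cE_*$ be sufficiently small on a time interval. Assume that $W\in L^\infty_tW^{1,15}$, $W_t\in L^2_tL^{30/7}$, $\div w\in L^1_tL^\infty$ and $g\in L^2_tH^1$. Assume also that
\[
\|r\|_8\ls1,\qquad \|W\|_{W^{1,4}}+\|(1+r)g_\theta\|_{3/2}\ls\eta,\qquad
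\div w\ge cP(r)-\beta(t),
\]
with $0\le\beta\in L^1_t$. Then
\begin{equation}\label{rel}
\cE'+c\,\cD\le C(1+\beta)(\cE+\cP_R)+C\cR^2+C\|E\|_{12/5}^2+C\Upsilon,
\end{equation}
where
\[
\Upsilon=\cP_R^{4/3}\|g\|_6^2+\cP_R^{6/5}\|E\|_{30/7}^2+\|h\|_{6/5}\|g\|_6+\|h\|_{30/23}\|E\|_{30/7}.
\]
The inequality may be integrated from any admissible time.
\end{lemma}

\begin{proof}
Let $\mathfrak f(\rho,\Theta)=\rho(e-\Theta s)(\rho,\Theta)-H-\Theta h$. Then
\[
\rho\,\mathfrak f_\rho-\mathfrak f=p(r,\Theta),\qquad \mathfrak f_\Theta=-\rho s(\rho,\Theta)-h,
\]
and
\[
\cE=E_0-\int\rho u\cdot w+\frac12\int\rho|w|^2-\int\Theta\rho s-\int\mathfrak f(\rho,\Theta).
\]
Test the momentum equation with $w$, the continuity equation with $|w|^2/2$, and the entropy inequality with $\Theta$. The function $\mathfrak f$ is continuous and is affine in $\rho$ for $\rho\ge3R$, so the renormalized equation applies to it. These tests are justified by mollifying $W$. Indeed $\rho u,\rho s\in L^2_tL^{30/23}$, $\rho|u|^2\in L^1_tL^{15/14}$ and $p\in L^\infty_tL^1$. We obtain
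\begin{align*}
\cE'+\int\frac1\xi\Big(\bS:\na u+\frac{\kappa|\na\theta|^2}\theta\Big)
\le{}&-\int\rho y\cdot\dot w+\int\bS:\na w+\int p(r,\Theta)\div u-\int p\div w\\
&-\int\Big(c_v\rho\log\xi+\frac{4a}3(\theta^3-\Theta^3)-h\Big)\dot\Theta+\int\frac{\kappa\na\theta\cdot\na\Theta}\theta .
\end{align*}
Now pair $\cN(r,W)-m(r,\Theta)g$ with $(y,\xi-1)$. By \eqref{close}, this pairing is $O(\cR\cD^{1/2})$. Combining it with the last inequality gives
\begin{equation}\label{rel2}
\cE'+I_1+I_2+I_3\le C\cR\cD^{1/2}+I_4+I_5 .
\end{equation}
With $N=\na u-\xi\na w$, the terms are
\begin{align*}
I_1&=\int\xi^{-1}\bS(\theta,N):N+\big(\bS(\theta,\na w)-\bS(\Theta,\na w)\big):N,\\
I_2&=\int\Theta\kappa(\theta)|\na\log\xi|^2+\big(\kappa(\theta)-\xi\kappa(\Theta)\big)\na\Theta\cdot\na\log\xi,\\
I_3&=\int\Big[P(\rho)-P(r)+(\rho-r)\theta+\frac a3\Theta^4\big(\xi^4-1-4(\xi-1)\big)\Big]\div w,\\
I_4&=-\int(\rho-r)(g_u\cdot y+c_vg_\theta\log\xi)+\int hg_\theta\\
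&\quad+\int g_\theta\Big[c_vr(\xi-1-\log\xi)-\frac{4a}3\Theta^3\big(\xi^3-1-3(\xi-1)\big)\Big],\\
I_5&=-\int\rho y\cdot E_u-\int\Big(c_v\rho\log\xi+\frac{4a}3(\theta^3-\Theta^3)-h\Big)E_\theta .
\end{align*}

We have $\mu(\theta)/\xi\gtrsim1$ and $N=\na y-(\xi-1)\na w$. Korn's inequality, the Lipschitz continuity of $\mu,\zeta$, and \eqref{elem} give
\[
I_1+I_2\ge c\big(\|\na y\|_2^2+\|\na X\|_2^2\big)-C\|X\na W\|_2^2,\qquad \|X\na W\|_2^2\ls\eta^2\cD .
\]
Since $\cE_*$ and $\eta$ are small, the set $\{|X|\le1\}$ has measure at least $1/2$, and $X^2\ls\Phi$ there. By \eqref{poin},
\[
\|y\|_{H^1}^2+\|X\|_{H^1}^2\ls\|\na y\|_2^2+\|\na X\|_2^2+\cE .
\]

The bracket in $I_3$ is nonnegative, and its integral is $O(\cE+\cP_R)$. Also $P(r)\ge K$ wherever $\rho>R$. Hence
\[
I_3\ge cK\int\big(P(\rho)-P(r)\big)-C\beta(\cE+\cP_R).
\]

Finally, H\"older's inequality and \eqref{elem} give
\begin{align*}
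|I_4|&\ls\|\rho-r\|_{3/2}\|g\|_6\cD^{1/2}+\|h\|_{6/5}\|g\|_6+\eta\cD,\\
|I_5|&\ls\big(\|r\|_8+\|1+\theta^{3/2}\|_{8/3}\big)\|E\|_{12/5}\cD^{1/2}
+\big(\|\rho-r\|_{5/3}\cD^{1/2}+\|h\|_{30/23}\big)\|E\|_{30/7}.
\end{align*}
Insert these bounds in \eqref{rel2}, and use \eqref{trunc} and Young's inequality.
\end{proof}

\section{Higher-order estimates}

In this section we construct the comparison flows on an interval $(0,T)$. There are four parameters. The numbers $\eta$ and $T$ are small, $\Lambda\ge1$ is large, and $R_0$ is chosen last and is large. Implicit constants do not depend on these parameters or on the level $j$. The symbol $o(1)$ denotes a quantity that tends to zero as $R_0\to\infty$, uniformly in $j$ and $t$. Set
\[
R_j=8^jR_0,\qquad K_j=P(R_j),\qquad r_j=r_{R_j}(\rho).
\]
The quantities \eqref{defs} for a pair $(W_j,g_j)$ at level $R_j$ carry the index $j$. We put $\Theta_{-1}=\ti$ and
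\[
m_j=m(r_j,\Theta_{j-1}),\qquad \Gamma_j=\int m_jg_j\cdot g_j .
\]

\begin{proposition}\label{prop}
The parameters can be chosen, with $T$ as small as we please, so that the following holds. Suppose that $\cE_*\le K_0^{-6}$ a.e.\ on $(0,T)$. Then there are times $0=t_0<t_1<\dots<T/2$ and pairs $(W_j,g_j)$ on $(t_j,T)$ such that $\Theta_j\in L^\infty_tC^n$ for every $n$, and
\begin{gather}
\|W_j\|_{L^\infty_tW^{1,4}}\ls\eta,\qquad \|\na W_j\|_{L^\infty_tL^{15}}\ls K_j^{6/5},\qquad \Gamma_j\le\eta^2,\label{H1}\\
\|g_j\|_{L^2_tH^1}+\|\dot W_j\|_{L^2_tW^{1,30/17}}+\|\na w_j\|_{L^4_tL^{24/5}}+\|\na\Theta_j\|_{L^2_tL^{12}}\ls\eta,\label{H2}\\
\|E_j\|_{L^2_tL^{12/5}}\ls\eta K_j^{-2},\qquad \|E_j\|_{L^2_tL^{30/7}}\ls K_j^{-3/5},\label{H3}\\
\esssup_{(t_j,T)}\cE_j+\int_{t_j}^T(\cD_j+\cR_j^2)\,dt\le K_j^{-4}.\label{H4}
\end{gather}
For $j\ge1$, we also have $\div w_j\in L^1_tL^\infty$ and
\begin{equation}\label{H5}
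\div w_j\ge cP(r_j)-\beta_j(t),\qquad \beta_j\ge0,\qquad \|\beta_j\|_{L^{4/3}_t}\ls1 .
\end{equation}
\end{proposition}

The proof is by induction and occupies the rest of this section. We also prove that $t_{j+1}-t_j\le\Lambda/K_j$, and that there are numbers $\Gamma_j^0$ with $\Gamma_0^0=0$ and
\begin{equation}\label{H6}
\Gamma_j(t)\le\Gamma_j^0+C\eta^2(t-t_j)^{1/21}+CK_j^{-2/5}\quad\text{a.e.},\qquad
\Gamma_{j+1}^0\le\Gamma_j(t_{j+1})+CK_j^{-1}.
\end{equation}
The time $t_{j+1}$ will be one at which the first inequality holds. Summing geometric series then gives $t_j=o(1)$ and $\Gamma_j^0=o(1)$.

For $j=0$ take $W_0=g_0=0$. By \eqref{ETh} and \eqref{entropy},
\[
\cE_0\ls\cE_*,\qquad \cR_0^2\ls\|p(r_0,\ti)-p(\bar\rho,\ti)\|_2^2\ls K_0\cE_*,\qquad \int_0^T\cD_0\,dt\ls K_0^{-5}.
\]
Thus \eqref{H4} holds for large $R_0$, and the other bounds are trivial.

Assume now that the levels $0,\dots,j$ have been constructed. Quantities of level $j$ carry a superscript minus sign, and quantities of level $j+1$ carry no index. Write
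\[
V=(v,\vt-\ti)=W_j,\qquad y^-=u-v,\qquad M=K^3,\qquad J=e^{\Delta/M^2},
\]
and freeze the coefficients at $V$:
\[
\bA=\bA(\vt),\quad \cA=\div(\bA\na\,\cdot\,),\quad m=m(r,\vt),\quad \Sigma=\Sigma(r,\vt),\quad F=F(r,V).
\]

\subsection{Density tails and the choice of initial data}

\begin{lemma}\label{lem:tail}
For a.e.\ $t\in(t_j,T)$,
\begin{gather}
\cP_R\ls\cE^-,\qquad K\cP_R\ls\cD^-,\qquad \cP_{R^-}\ls K^{-4},\label{tail}\\
\|P(r)-P(\bar\rho)\|_{24/5}+\|r-\bar\rho\|_8+\|\rho-\bar\rho\|_{3/2}+\|V\|_\infty=o(1).\label{small}
\end{gather}
\end{lemma}

\begin{proof}
The first two bounds follow from \eqref{trunc}. In the same way, \eqref{H4} gives $\cP_{R_i}\ls K_i^{-4}$ for $1\le i\le j+1$. For $i=0$ this bound follows from $\cP_{R_0}\ls\cE_*$. Splitting the range of $\rho$ at the levels $R_i$ gives
\[
\int|P(r)-P(\bar\rho)|^{24/5}\ls K_0^{19/5}\cE_*+\sum_{i\le j+1}K_i^{19/5}\cP_{R_i}\ls K_0^{-1/5}.
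\]
This also bounds $\|r-\bar\rho\|_8$, because $24\gamma/5\ge8$. The bound for $\rho-\bar\rho$ follows from \eqref{ETh}. Finally,
\[
\int\rho|v|^2+\|\vt-\ti\|_2^2\ls\cE^-+\cE_* .
\]
Hence $\|V\|_2=o(1)$, and interpolation with \eqref{H1} gives $\|V\|_\infty=o(1)$.
\end{proof}

By Chebyshev's inequality, there is an admissible time $t_*=t_{j+1}$ in $(t_j,t_j+\Lambda/K_j)$ at which
\begin{equation}\label{good}
\cD^-+(\cR^-)^2\ls K^{-3}/\Lambda,\qquad \|g^-\|_{H^1}^2\ls K .
\end{equation}
We choose it so that all the almost-everywhere bounds above hold at $t_*$, and so that $F(t_*)$ agrees with the weakly continuous representative of $F$. The existence of this representative follows from the bound for $\cT F$ in the proof of Lemma \ref{lem:lin}.

\begin{lemma}\label{lem:restart}
There are $Z,\varphi_*\in H^1$ such that, at time $t_*$, the function $W_*=U+Z$ satisfies
\begin{gather}
\cA W_*-\div\Sigma=J(mJ\varphi_*-F),\label{init}\\
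\|Z\|_{H^1}^2+K\|\sqrt m\,JZ\|_2^2\ls(\Lambda^{-1}+o(1))K^{-3},\label{Z}\\
\Gamma^0_{j+1}:=\|\sqrt m\,J\varphi_*\|_2^2\le\Gamma^-(t_*)+CK^{-1}.\label{G0}
\end{gather}
\end{lemma}

\begin{proof}
Set $\varphi_*=g^-+KZ$. Since $\cN(r,V)=\cA V-\div\Sigma+F$, equation \eqref{init} becomes
\[
\cA Z-KJ(mJZ)=\cA(V-U)+\big[J(mJg^--F)-(mg^--F)\big]+\big[mg^--\cN(r,V)\big].
\]
By \eqref{poin} and the Lax--Milgram theorem, this has a solution $Z\in H^1$. The left side of \eqref{Z} is bounded by the square of the $H^{-1}$ norm of the right side.

The first term on the right has norm $O((\cD^-)^{1/2})$, by \eqref{close}. By \eqref{moll} and $\|m\|_3+\|F\|_2\ls1$, the first bracket has norm $O(M^{-1}K^{1/2})$. The second bracket has norm at most a constant times
\[
\cR^-+\|P(r)-P(r^-)\|_2+\|r-r^-\|_{3/2}\|g^-\|_6 .
\]
Here we used $0\le r-r^-\ls P(r)-P(r^-)$. Now
\[
\|P(r)-P(r^-)\|_2^2\ls K\int\big(P(\rho)-P(r^-)\big)\ls\cD^-,\qquad
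\|r-r^-\|_{3/2}\ls\cP_{R^-}^{2/3}\ls K^{-8/3}.
\]
Together with \eqref{good}, these estimates prove \eqref{Z}.

By \eqref{H4}, $\|\Theta_j-\Theta_{j-1}\|_2\ls K^{-2}$. Hence $\|m-m^-\|_{3/2}\ls K^{-2}$, and
\[
\|\sqrt m\,g^-\|_2^2\le\Gamma^-+CK^{-2}\|g^-\|_6^2\le\Gamma^-+CK^{-1}.
\]
Also $\|\sqrt m\,(J-1)g^-\|_2+K\|\sqrt m\,JZ\|_2\ls K^{-1}$. This proves \eqref{G0}.
\end{proof}

\subsection{The comparison flow}

For a field $\sigma=(\sigma_1,\sigma_2,\sigma_3)$, put $(\sigma\star\na u)_k=\sigma_i\partial_iu^k$. We have
\[
\cT\div\sigma=\div(\cT\sigma-\sigma\star\na u),\qquad
\cT\partial_iW=\partial_i\dot W+\div u\,\partial_iW-\partial_iu\cdot\na W .
\]
Consequently,
\begin{equation}\label{comm}
\cT\div(\bA\na W-\Sigma)=\cA\dot W+\div\big[\dot\bA\na W+\cB(\na u,\na W)+\Sigma\star\na u-\cT\Sigma\big],
\end{equation}
where $\cB$ is a bilinear expression with bounded coefficients.

We would like to use $\dot W$ as the unknown, but $\cB(\na u,\na W)$ need not lie in $L^2$. We therefore replace $u$ by $v$ in this one term. On $(t_*,T)$ we solve the linear system
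\begin{equation}\label{lin}
\begin{cases}
\cA W-\div\Sigma=Q,\qquad Q:=J(mJ\varphi-F),\\
\cT Q=\cA\varphi+\div f,\qquad f:=\dot\bA\na W+\cB(\na v,\na W)+\Sigma\star\na u-\cT\Sigma,\\
\dfrac d{dt}\displaystyle\int W=\int(\varphi-u\cdot\na W),
\end{cases}
\end{equation}
with initial values given by $\varphi_*$ and $W_*$. We then set $g=J\varphi$.

\begin{lemma}\label{lem:lin}
Problem \eqref{lin} has a solution for which \eqref{H1}--\eqref{H3}, \eqref{H5} and \eqref{H6} hold at level $j+1$, and $\Theta\in L^\infty_tC^n$ for every $n$.
\end{lemma}

\begin{proof}
\emph{Step 1: bounds for the coefficients.} Let $I\subset(t_j,T)$ be an interval. We have $\dot\vt=g^-_\theta+E^-_\theta$ and $\|g^-_\theta\|_4\ls\eta^{1/4}\|g^-\|_6^{3/4}$. Hence \eqref{H2} and \eqref{H3} give
\begin{equation}\label{thdot}
\int_I\|\dot\vt\|_4^2\,dt\ls\eta^2|I|^{1/4}+K^{-6/5}.
\end{equation}
The renormalized equation gives $|\dot r|\ls r|\div u|$. By Lemma \ref{lem:chain},
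\begin{gather*}
|\cT m|\ls m\big(|\na u|+|\dot\vt|\big),\qquad
|\cT\Sigma|\ls(1+P(r))|\na u|+(1+r)|\dot\vt|,\\
|\cT F|\ls(1+r+|\na v|)\big(|\na\dot v|+|\na v||\dot\vt|+|\na v||\na u|\big).
\end{gather*}
The first of these is meant for each diagonal entry. Write $u=v+y^-$. Since $\|1+r+|\na v|\|_4\ls1$,
\[
\|\cT F\|_{60/49}\ls\|\na\dot v\|_{30/17}+\eta\|\dot\vt\|_4+\eta^2+\|\na v\|_{15}\|\na y^-\|_2 .
\]
The last term is $O(K^{6/5-2})$ in $L^2_t$. Thus
\begin{equation}\label{TF}
\|\cT F\|_{L^2_tL^{60/49}}\ls\eta,\qquad \|F\|_{L^\infty_tL^2}\ls\eta .
\end{equation}

\emph{Step 2: the energy estimate.} We use the Galerkin method for the second equation of \eqref{lin}, with $\varphi$ a trigonometric polynomial. Approximate $\varphi_*$ in $H^1$, adding a constant so that $\int Q=0$ at $t_*$. This condition holds for $\varphi_*$ by \eqref{init}, and the equation preserves it. The first equation then determines $\na W$ as an affine function of $\varphi$.

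The mass matrix is absolutely continuous in time. It is positive definite, because a nonzero trigonometric polynomial cannot vanish on a set of positive measure. We therefore obtain a linear system of ordinary differential equations with integrable coefficients.

Suppose that $\Gamma=\int mg\cdot g\le\eta^2$ on $I=(t_*,t)$, and put $\Psi=mg-F$. Then $\|mg\|_{16/9}\ls\eta$ and $\|\Psi\|_2\ls R^{1/2}\eta$. By \eqref{small} and Lemma \ref{lem:ell},
\begin{equation}\label{W14}
\|\na w\|_4\ls\|p(r,\vt)-p(\bar\rho,\ti)\|_4+\|mg\|_{12/7}\ls\eta,\qquad
\|\na\Theta\|_4\ls\|\Psi\|_{12/7}\ls\eta .
\end{equation}
Testing with $\varphi$ gives
\begin{align*}
\frac12\Gamma'+\int\bA\na\varphi:\na\varphi
={}&-\int f:\na\varphi+\int\cT F\cdot g-\frac12\int(\cT m)g\cdot g\\
&-\int\Psi\cdot(u\cdot\na)g+\int J\Psi\cdot(u\cdot\na)\varphi .
\end{align*}
By Step 1 and \eqref{W14},
\[
\|f\|_2\ls\eta+\|\dot\vt\|_4+K\|\na y^-\|_2 .
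\]
For the second term, use \eqref{TF} and $\|g_\theta\|_{60/11}\ls\eta^{1/20}\|\varphi\|_{H^1}^{19/20}$. For any fixed $\delta>0$,
\[
\int_I\Big|\int\cT F\cdot g\Big|\,dt\le\delta\int_I\|\varphi\|_{H^1}^2\,dt+C_\delta\eta^2|I|^{1/21}.
\]
In the last three terms, write $u=v+y^-$. The contributions of $v$ and $\dot\vt$ are bounded by a constant times
\[
\eta\|\varphi\|_{H^1}^2+\eta\big(\eta+\|\dot\vt\|_4\big)\|\varphi\|_{H^1}.
\]
By \eqref{moll}, the contributions of $y^-$ are bounded by a constant times
\begin{align*}
&\|\na y^-\|_2R^{1/2}\Gamma^{1/2}\|g\|_\infty+\|y^-\|_6\big(\|\Psi\|_2\|\na g\|_3+\|J\Psi\|_3\|\na\varphi\|_2\big)\\
&\qquad\ls(RM\cD^-)^{1/2}\|\varphi\|_{H^1}.
\end{align*}
Here $RM\int\cD^-dt\ls K^{3/5+3-4}=K^{-2/5}$. Using \eqref{poin}, \eqref{thdot} and the smallness of $\eta$, we arrive at
\begin{equation}\label{Gam}
\Gamma(t)+c\int_{t_*}^t\|\varphi\|_{H^1}^2\,dt'\le\Gamma(t_*)+C\eta^2(t-t_*)^{1/21}+CK^{-2/5}.
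\end{equation}
Since $\Gamma^0_{j+1}=o(1)$, the right side is less than $\eta^2$ when $T$ is small and $R_0$ is large. By continuity, $\Gamma\le\eta^2$ and \eqref{Gam} hold up to time $T$.

The system is linear, so a weak limit of the Galerkin solutions solves it and obeys the same bounds for a.e.\ $t$. This proves \eqref{H6} and $\|\varphi\|_{L^2_tH^1}\ls\eta$.

\emph{Step 3: spatial regularity.} By \eqref{small}, \eqref{good} and \eqref{Z}, $\|W_*\|_2=o(1)$. The third equation of \eqref{lin} then bounds the mean of $W$ by $o(1)+CT^{1/2}\eta$. With \eqref{W14}, this gives $\|W\|_{W^{1,4}}\ls\eta$. Next, Lemma \ref{lem:ell} and \eqref{moll} give
\begin{align*}
\|\na W\|_{15}&\ls K+\|J\Psi\|_{5/2}\ls K+M^{3/10}R^{1/2}\ls K^{6/5},\\
\|\na w\|_{24/5}&\ls o(1)+\|mg\|_{16/9}^{1/2}\|mg\|_2^{1/2}\ls o(1)+\eta^{1/2}\|\varphi\|_{H^1}^{1/2},\\
\|\na\Theta\|_{12}&\ls\|\Psi\|_{12/5}\ls\|\varphi\|_{H^1}+\|\na v\|_{24/5}^2+\eta .
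\end{align*}
The function $\Theta$ solves $\div(\kappa(\vt)\na\Theta)=J\Psi_\theta$. Thus it is smooth in $x$, uniformly in $t$.

Apply \eqref{flux} with $p=p(r,\vt)$. It gives
\[
\|G\|_\infty\ls1+\|r\|_8\|g\|_6+\|\na\vt\|_{12}\|\na w\|_{24/5},
\]
which is bounded in $L^{4/3}_t$. Since $P(r)\le p(r,\vt)\ls K$, we obtain $\div w\in L^1_tL^\infty$ and \eqref{H5} with $\beta=C\|G\|_\infty$.

\emph{Step 4: the material derivative.} We have $Q_t,\Sigma_t\in L^2_tH^{-1}$ and $\bA_t\in L^2_tL^4$, and $\bA$ is smooth in $x$. Time differences in the first equation of \eqref{lin} show that $W_t\in L^2_tH^{-n}$ for some $n$. Therefore \eqref{comm} holds in distributions. Comparing it with \eqref{lin} gives
\[
\cA(\dot W-\varphi)=-\div\cB(\na y^-,\na W),\qquad \int(\dot W-\varphi)=0 .
\]
By Lemma \ref{lem:ell},
\[
\|\dot W-\varphi\|_{W^{1,4/3}}\ls\eta\|\na y^-\|_2,\qquad
\|\dot W-\varphi\|_{W^{1,30/17}}\ls K^{6/5}\|\na y^-\|_2 .
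\]
These spaces embed in $L^{12/5}$ and $L^{30/7}$, respectively, and $\|\na y^-\|_{L^2_tL^2}\ls K^{-2}$. Moreover, \eqref{moll} gives
\[
\|\varphi-g\|_{L^2_tL^{12/5}}\ls\eta K^{-9/4},\qquad \|\varphi-g\|_{L^2_tL^{30/7}}\ls\eta K^{-3/5}.
\]
This proves \eqref{H3} and completes \eqref{H2}. It also gives $W_t=\dot W-u\cdot\na W\in L^2_tL^{30/7}$.

It remains to check that the constants do not grow with $j$. The bounds for $\Gamma$, $\varphi$ and $w$ have constants independent of those at level $j$. Indeed, the latter enter them only together with a small power of $\eta$ or $T$, or in an $o(1)$ term. The constants for $\Theta$ depend only on these and on the constants for $v$. The remaining constants depend only on those already fixed.
\end{proof}

\subsection{Improvement of the error}

\begin{lemma}\label{lem:acc}
If $\eta$, $T$ and $\Lambda^{-1}$ are small and $R_0$ is large, then \eqref{H4} holds at level $j+1$.
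\end{lemma}

\begin{proof}
\emph{Step 1: the initial error.} We work at time $t_*$, where $W=W_*=U+Z$. By \eqref{trunc}, \eqref{tail} and \eqref{good},
\[
\int(H+\Theta h)\ls\cP_R\ls K^{-4}/\Lambda .
\]
Let $O=\{\theta\notin[\ti/2,2\ti]\}$. Outside $O$ we have $\Phi\ls(1+\rho)|Z_\theta|^2$. By \eqref{moll} and \eqref{Z},
\begin{align*}
\int\rho|Z_u|^2+(1+\rho)|Z_\theta|^2
&\ls\|\sqrt m\,JZ\|_2^2+\big(RM^{-2}+\|\rho-r\|_{3/2}\big)\|Z\|_{H^1}^2\\
&\ls(\Lambda^{-1}+o(1))K^{-4}.
\end{align*}
On $O$ we have $|X^-|\gtrsim1$, and so $\Phi\ls(1+r)|X^-|^4+(\rho-r)|X^-|^2$. Hence
\[
\int_O\Phi\ls(\cD^-)^2+\cP_R^{2/3}\cD^-\ls K^{-17/3}.
\]
Altogether,
\begin{equation}\label{E0}
\cE(t_*)\ls(\Lambda^{-1}+o(1))K^{-4}.
\end{equation}

\emph{Step 2: the residual.} By the first equation of \eqref{lin},
\begin{align*}
\cN(r,W)-m(r,\Theta)g={}&\div\big[(\bA(\Theta)-\bA)\na W-(\Sigma(r,\Theta)-\Sigma)\big]\\
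&+F(r,W)-F+(m-m(r,\Theta))g+(J-1)\Psi .
\end{align*}
Two terms here have coefficients that are not small. For the pressure term, \eqref{small} gives
\[
\|\Sigma(r,\Theta)-\Sigma\|_2\ls\|\Theta-\vt\|_2+o(1)\|\Theta-\vt\|_6 .
\]
In $F(r,W)-F$, the term $\pi(\bar\rho,\ti)\div(w-v)$ has $H^{-1}$ norm $O(\|w-v\|_2)$. The last term has $H^{-1}$ norm $O(M^{-1}R^{1/2})$. All the other terms are $O(\eta\|W-V\|_{H^1})$ in $H^{-1}$, by \eqref{H1}, \eqref{small} and $L^{6/5}\subset H^{-1}$. Applying \eqref{close} to both $W$ and $V$, we get
\begin{equation}\label{res}
\cR^2\ls\cE+\cE^-+\eta^2(\cD+\cD^-)+K^{-27/5}.
\end{equation}

\emph{Step 3: the dense part of the gas.} By \eqref{tail} and \eqref{H4},
\[
\esssup\cP_R\ls K^{-4},\qquad \int\cP_R\,dt\ls K^{-5}.
\]
Thus \eqref{trunc} gives $\|h\|_{L^2_tL^q}\ls K^{1/10-5/q}$ for $1\le q<5/3$. Using \eqref{H2} and \eqref{H3} for the four terms of $\Upsilon$ in order, we obtain
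\begin{equation}\label{ups}
\int_{t_*}^T\Upsilon\,dt\ls K^{-16/3}+K^{-6}+K^{-61/15}+K^{-13/3}=o(1)K^{-4}.
\end{equation}

\emph{Step 4: conclusion.} Lemmas \ref{lem:tail} and \ref{lem:lin} verify the hypotheses of Lemma \ref{lem:rel}. Insert \eqref{res} in \eqref{rel} and absorb $\eta^2\cD$. This gives
\[
\cE'+c\,\cD\le C(1+\beta)(\cE+\cE^-)+C\big(\eta^2\cD^-+\|E\|_{12/5}^2+\Upsilon+K^{-27/5}\big).
\]
By \eqref{H5}, $\int(1+\beta)\,dt\ls T^{1/4}$. Gr\"onwall's inequality, together with \eqref{H3} and \eqref{E0}--\eqref{ups}, yields
\[
\esssup\cE+\int_{t_*}^T(\cD+\cR^2)\,dt\le C\big(\Lambda^{-1}+T^{1/4}+\eta^2+o(1)\big)K^{-4}.
\]
The right side is at most $K^{-4}$ for a suitable choice of the parameters.
\end{proof}

This completes the induction and proves Proposition \ref{prop}.

\section{Proofs of Theorems \ref{th1} and \ref{th2}}

\begin{proof}[Proof of Theorem \ref{th2}]
Fix the parameters in Proposition \ref{prop} with $T\le\tau$, and put $\varepsilon=K_0^{-6}$. We may apply the proposition on $(t',t'+T)$ for every $t'\ge t_0$. It suffices to prove uniform bounds on the last quarter of each such interval. We translate so that $t'=0$, and work on $(T/2,T)$.

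By \eqref{close} and \eqref{H4}, $W_j\to U$ in $L^2_tH^1$. Hence $\dot W_j\to\dot U$ in distributions. By \eqref{H2} and \eqref{H3}, $g_j\rightharpoonup\dot U$ in $L^2_tH^1$. Passing to the limit in \eqref{H1}, \eqref{H2} and \eqref{small} gives
\[
\|U\|_{L^\infty_tW^{1,4}}+\|\sqrt\rho\,\dot u\|_{L^\infty_tL^2}+\|\dot\theta\|_{L^\infty_tL^2}+\|\dot U\|_{L^2_tH^1}\ls\eta,
\qquad \|P(\rho)\|_{L^\infty_tL^{24/5}}\ls1 .
\]
Since $\eta$ is small, $\ti/2\le\theta\le2\ti$. Since $\cR_j\to0$ in $L^2_t$, we also obtain $m(\rho,\theta)\dot U=\cN(\rho,U)$, which is \eqref{strong}. A weak limit in \eqref{H5} gives
\[
\div u\ge cP(\rho)-\beta(t),\qquad \beta\ge0,\qquad \|\beta\|_{L^{4/3}_t}\ls1 .
\]

To bound the density, define
\[
\hat\rho(t)=\big(ca_0\gamma(t-T/2)\big)^{-1/\gamma}\exp\int_{T/2}^t\beta\,dt' .
\]
Then $\hat\rho'/\hat\rho\ge\beta-cP(\hat\rho)$. Let $Y$ be smooth and nondecreasing, zero on $[0,1]$, positive on $(1,\infty)$ and constant near infinity. The renormalized equation gives
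\[
\frac d{dt}\int\rho\,Y(\rho/\hat\rho)=-\int\frac{\rho^2}{\hat\rho}\,Y'(\rho/\hat\rho)\Big(\div u+\frac{\hat\rho'}{\hat\rho}\Big)\le0 .
\]
The integral $\int\rho\,Y(\rho/\hat\rho)$ tends to zero as $t\downarrow T/2$, because $\hat\rho\to\infty$ and $\rho\in L^\infty_tL^8$. Hence $\rho\le\hat\rho$. This proves \eqref{bounds} on $(3T/4,T)$.

On that interval, $p$ is bounded and $\rho\dot u\in L^\infty_tL^2$. Lemma \ref{lem:ell} gives $u\in L^\infty_tW^{1,6}$. The second equation in \eqref{strong} then gives $\Delta\int_0^\theta\kappa(z)\,dz\in L^\infty_tL^2$, and therefore $\theta\in L^\infty_tH^2$. This proves \eqref{hoff}. Finally, $U_t=\dot U-u\cdot\na U\in L^2_tL^6$ and $U\in L^\infty_tW^{1,6}$. Hence $U$ is H\"older continuous in $(x,t)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th1}]
Let $\varepsilon$ be given by Theorem \ref{th2} with $\tau=1$. By Lemma \ref{lem:decay}, $\cE_*\le\varepsilon$ after a time $t_0$ that depends only on the stated quantities. Theorem \ref{th2} gives \eqref{bounds}--\eqref{strong} with $T_*=t_0+1$.

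By \eqref{ETh}, \eqref{bounds} and Lemma \ref{lem:decay}, the norms $\|\rho-\bar\rho\|_2$, $\|\sqrt\rho\,u\|_2$ and $\|\theta-\ti\|_2$ decay exponentially. Testing the first equation in \eqref{strong} with $u$ gives
\[
\|\na u\|_2^2\ls\|p-p(\bar\rho,\ti)\|_2^2+\|\sqrt\rho\,\dot u\|_2\|\sqrt\rho\,u\|_2 .
\]
Thus $\|u\|_{H^1}$ decays exponentially as well. Interpolating with the bounds for $\rho$ in $L^\infty$, for $u$ in $W^{1,6}$ and for $\theta$ in $H^2$ proves \eqref{decay}.
\end{proof}

\end{document}
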